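\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{{\mathbb H}^2}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pr}{\operatorname{pr}}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title[A uniform Ehrenpreis theorem]{A uniform Ehrenpreis theorem for compact and infinite Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove that every hyperbolic Riemann surface with injectivity radius at least $\epsilon\leq 1/2$, compact or infinite, has a cover of degree at most $\epsilon^{-k}$ which is $(1+\epsilon)$-bi-Lipschitz to the quotient of the hyperbolic plane by a subgroup of the $(2,4,6)$ triangle group. Here $k$ is an absolute constant. Consequently, a hyperbolic surface has finite covers which are almost conformal to covers of a given compact surface if and only if its injectivity radius is bounded below. For compact surfaces, we obtain the Ehrenpreis theorem of Kahn and Markovic with a universal polynomial bound on the degrees and with the optimal dependence on the genera. The proof does not use mixing.
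\end{abstract}

\maketitle

\section{Introduction}

Two compact Riemann surfaces of genus at least two rarely have a common unbranched finite cover. Ehrenpreis \cite{Ehrenpreis} conjectured, and Kahn and Markovic \cite{KM} proved, that they always have finite covers which are related by a $(1+\epsilon)$-quasiconformal map. Equivalently, after passing to a finite cover and making an arbitrarily small deformation, every such surface is uniformized by a subgroup of one fixed arithmetic group.

Bowen \cite{Bowen1} had earlier proved a weak form of the conjecture, in which the covers may have infinite degree. Luo \cite{Luo} recently showed that the degrees can be taken polynomial in $1/\epsilon$, with constants that depend on the two surfaces. The method of Kahn and Markovic rests on the exponential mixing of the geodesic flow. The rate of mixing is not uniform over compact surfaces, and the method does not apply to surfaces of infinite area.

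For infinite Riemann surfaces, \v Sari\'c and Whitney \cite{SW} proved that a surface with a bounded ideal triangulation is quasiconformal to the quotient of $\HH$ by a subgroup of $PSL_2(\Z)$. Their surfaces have punctures near every point, and the dilatation of the map depends on the shears. Without punctures, even a coarse uniform statement of this kind has been missing. Fletcher, Kahn, and Markovic \cite{FKM} asked whether every compact surface with large injectivity radius is at a bounded Teichm\"uller distance from a cover of a fixed genus two surface. They also showed that these covers are not $\delta$-dense in any unit ball of any Teichm\"uller space when $\delta$ is small.

Our main result is that a cover of bounded degree always suffices to make the distance small, whatever the topology of the surface. All surfaces below carry their complete hyperbolic metrics, and all covers are unbranched.

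\begin{thm}
\label{thm:main}
There exists an absolute constant $k$ with the following property. Let $0<\epsilon\leq 1/2$, and let $X$ be a hyperbolic Riemann surface of finite or infinite type whose injectivity radius is at least $\epsilon$ at every point. Then $X$ has a cover of degree at most $\epsilon^{-k}$ which admits an orientation-preserving $(1+\epsilon)$-bi-Lipschitz diffeomorphism onto $\HH/\Lambda'$, where $\Lambda'$ is a torsion-free subgroup of the $(2,4,6)$ triangle group.
\end{thm}

We assume no upper bound on the injectivity radius. The theorem applies to all surfaces without punctures that have bounded geometry, whether or not they have a bounded pants decomposition (see \cite{BPV}). The bound has to be at least polynomial, since a closed geodesic of length $2\epsilon$ must be unwrapped to a definite length.

The triangle group can be replaced by the group of any compact surface.

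\begin{thm}
\label{thm:two}
There exists an absolute constant $k$ with the following property. Let $X$ and $\epsilon$ be as in Theorem \ref{thm:main}, and let $S$ be a compact hyperbolic surface of genus $g$ with injectivity radius at least $\epsilon$. Then $X$ has a cover of degree at most $\epsilon^{-k}(g-1)$ which is $(1+\epsilon)$-bi-Lipschitz to a cover of $S$.

In particular, if $X$ is compact of genus $h$, then the two covers have genus at most $1+\epsilon^{-k}(g-1)(h-1)$.
\end{thm}

The second part contains the theorem of Kahn and Markovic, and the bound of Luo with a universal exponent. The factor $(g-1)(h-1)$ cannot be improved in general, as the Euler characteristic shows when $g-1$ and $h-1$ are coprime.

For infinite surfaces we obtain a complete criterion. Recall that the $(2,4,6)$ triangle group is arithmetic \cite{Takeuchi}, and that a finite cover $X'\to X$ embeds the Teichm\"uller space $T(X)$ into $T(X')$.

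\begin{thm}
\label{thm:criterion}
The following are equivalent for a hyperbolic Riemann surface $X$.
\begin{enumerate}
\item The injectivity radius of $X$ has a positive lower bound.
\item Some finite cover of $X$ is quasiconformal to a cover of a compact hyperbolic surface.
\item For every compact hyperbolic surface $S$ and every $K>1$, some finite cover of $X$ is $K$-quasiconformal to a cover of $S$.
\end{enumerate}
In this case, the points uniformized by subgroups of the $(2,4,8)$ triangle group, or of any other fixed cocompact Fuchsian group, are dense in the union of the spaces $T(X')$ over all finite covers $X'$ of $X$.
\end{thm}

Surfaces with punctures do not satisfy (1), and we do not treat them. Our results answer the question of Fletcher, Kahn, and Markovic up to a cover of universally bounded degree. We do not decide whether the degree can be taken to be one.

We prove Theorem \ref{thm:main} by gluing immersed hexagons which are close to the regular right-angled hexagon. The time map of the geodesic flow is first replaced by a permutation of a fine discrete set of unit tangent vectors. The orbits of this permutation are broken geodesics which are equidistributed by construction, and this takes the place of mixing. We then look for non-negative rational weights on the hexagons having three alternate sides on these curves, such that the other sides cancel. The Haar measure gives an approximate solution. Its error defines a $1$-cycle in the unit tangent bundle, and the main step is to show, using the Gauss--Bonnet formula, that this cycle bounds a small chain with bounded denominators. Such a chain gives a correction which keeps the weights non-negative. Finally, one more cover of bounded degree makes the two sides of each curve fit together.

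The plan of assigning weights to immersed pieces and correcting them by homology comes from \cite{KM}. Approximating a measure-preserving map by a permutation of cells is an idea of Lax \cite{Lax}; see Bowen \cite{Bowen2} for related approximations of actions of free groups. The construction of covers with prescribed boundary monodromy is classical \cite{Husemoller}, and our use of bounded flows follows Block and Weinberger \cite{BW}. We use no result of \cite{KM} or \cite{Luo}.

\section{The regular hexagon tessellation and approximate actions}
\label{sec:actions}

Let $H_0\subset\HH$ be the regular right-angled hexagon, with its boundary oriented counterclockwise, and let $o$ be one of its vertices. Denote by $\tau$ the counterclockwise rotation by $2\pi/3$ about the center of $H_0$, by $\sigma$ the half-turn about the midpoint of the side ending at $o$, and by $\iota$ the half-turn about $o$. Then $a=\tau\sigma$ translates along the side starting at $o$ by the length of that side. The vertices of $H_0$ are $o,ao,\tau o,\tau ao,\tau^2o$ and $\tau^2ao=\sigma o$.

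Consider the quadrilateral spanned by $o$, the center of $H_0$, and the midpoints of the two sides at $o$. The orientation-preserving subgroup of its reflection group is
\begin{equation}
\label{eq:presentation}
\Lambda=\langle \sigma,\tau,\iota\ :\ \sigma^2=\tau^3=\iota^2=1,\ \iota a\iota=a^{-1}\rangle .
\end{equation}
The quadrilateral is a union of two $(2,4,6)$ triangles. Hence $\Lambda$ has index two in the $(2,4,6)$ triangle group, and $\HH/\Lambda$ has area $\pi/3$.

The subgroup $\Lambda_0=\langle\sigma,\tau\rangle$ is the free product $\Z/2*\Z/3$. The hexagons $gH_0$ with $g\in\Lambda_0$ are attached along the sides $[go,g\sigma o]$ in the pattern of a trivalent tree. Their union is a convex region whose boundary geodesics correspond to the cosets $g\langle a\rangle$.

We identify $G=PSL_2(\R)$ with the unit tangent bundle of $\HH$, so that the identity is the vector at $o$ pointing to $ao$. The projection is $\pr(g)=go$. We normalize the Haar measure so that it projects to the hyperbolic area. We also fix a left-invariant Riemannian metric on $G$ which is invariant under right multiplication by $\sigma$.

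Until \S\ref{sec:covers}, we fix $X=\HH/\Gamma$ with injectivity radius at least $\epsilon$, where $\epsilon$ is less than a small absolute constant. All constants in $O(\cdot)$ are absolute.

A {\it set over $G$} is a set with a free left action of $\Gamma$ and an equivariant map to $G$. We denote a point and its image in $G$ by the same letter. Thus $xg$ is a product in $G$, while a right action on the set is written $x\cdot g$.

\begin{prop}
\label{prop:action}
Let $\Omega^*$ be a non-empty set over $G$ with at most $N$ points over each unit ball. Assume that $\Lambda$ acts on $\Omega^*$ on the right, commuting with $\Gamma$, and that
$$
\dist(x\cdot s,xs)=O(\epsilon)
$$
for all $x\in\Omega^*$ and $s\in\{\sigma,\tau,\iota\}$. Then $X$ has a cover of degree $O(N)$ which is $(1+O(\epsilon))$-bi-Lipschitz diffeomorphic, preserving orientation, to $\HH/\Lambda'$ for a torsion-free subgroup $\Lambda'<\Lambda$.
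\end{prop}

\begin{proof}
Fix $x\in\Omega^*$ and let $g_\lambda\in G$ be the image of $x\cdot\lambda$. Let $\Lambda'$ consist of all $\lambda$ with $x\cdot\lambda\in\Gamma x$. The equation $x\cdot\lambda=\psi(\lambda)x$ defines a homomorphism $\psi:\Lambda'\to\Gamma$, and $g_{\lambda'\lambda}=\psi(\lambda')g_\lambda$ for $\lambda'\in\Lambda'$.

Fix a smooth compactly supported function $\zeta\geq0$ on $\HH$ whose $\Lambda$-translates sum to $1$. In the hyperboloid model, let $f(z)$ be the point of $\HH$ on the ray through
$$
\sum_{\lambda\in\Lambda}\zeta(\lambda^{-1}z)\,g_\lambda\lambda^{-1}z .
$$
Then $f\circ\lambda'=\psi(\lambda')\circ f$ for $\lambda'\in\Lambda'$. For $\kappa$ in a fixed finite subset of $\Lambda$, the element $g_\lambda^{-1}g_{\lambda\kappa}\kappa^{-1}$ is within $O(\epsilon)$ of the identity. Therefore $g_\lambda^{-1}\circ f\circ\lambda$ is within $O(\epsilon)$ of the identity in the $C^1$ sense on a fundamental domain of $\Lambda$. It follows that $f$ is an orientation-preserving local diffeomorphism whose differential is $(1+O(\epsilon))$-bi-Lipschitz. By completeness $f$ is a covering map, and hence a diffeomorphism of $\HH$. In particular, $\psi$ is injective.

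It remains to bound the index of $\psi(\Lambda')$. Since $f$ is onto, for each $\gamma\in\Gamma$ there is $\lambda\in\Lambda$ with $\dist(\gamma,g_\lambda)=O(1)$. The point $\gamma^{-1}x\cdot\lambda$ lies over a fixed ball in $G$, and it determines the coset $\psi(\Lambda')\gamma$. Thus there are $O(N)$ cosets.
\end{proof}

\section{The discrete geodesic flow and the gluing of hexagons}

\subsection{The discretization of the geodesic flow}

Let $0<\delta\leq\epsilon^2$ be a parameter, to be fixed in \S\ref{sec:initial}, and put
\begin{equation}
\label{eq:u}
D=\lceil\delta^{-4}\rceil,\qquad u=\frac{\pi}{3D}.
\end{equation}
The fact that $D$ is an integer will be needed in \S\ref{sec:homology}, even when $X$ is infinite.

\begin{lem}
\label{lem:discrete}
There exist a set $\Omega$ over $G$, functions $\chi_x\geq0$ on $G$ indexed by $x\in\Omega$, a permutation $t$ of $\Omega$, and an involution $x\mapsto x^*$ of $\Omega$, all $\Gamma$-equivariant, such that
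\begin{enumerate}
\item $\sum_x\chi_x=1$, $\int\chi_x=u$, and $\chi_x$ is supported within $O(\delta)$ of $x$;
\item $\dist(tx,xa)=O(\delta)$;
\item the image of $x^*$ in $G$ is $x\iota$, and $(tx)^*=t^{-1}x^*$;
\item $\Omega$ is a disjoint union of two sets which are invariant under $t$ and $\Gamma$ and are exchanged by $*$.
\end{enumerate}
\end{lem}

\begin{proof}
Take the Voronoi partition of $\Gamma\backslash G$ for a maximal $\delta$-separated set. Its cells have volume comparable to $\delta^3$, and their adjacency graph is connected with bounded valence. We transfer a subset of volume less than $2u$ along each edge of this graph so that every cell has volume divisible by $2u$. The amounts are determined by linear equations in $\R/2u\Z$. If $X$ is compact of genus $h$, the total volume is $4\pi(h-1)=2u\cdot6D(h-1)$, and we solve the equations along a spanning tree. Otherwise the graph is infinite. Any finite set of the equations is then solved by sending the excess to cells outside of that set, and a solution exists by compactness.

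Since $u$ is much smaller than $\delta^3$, each cell can make its transfers out of its original volume. Subdividing the new cells and lifting, we get a $\Gamma$-invariant partition of $G$ into sets $C_x$, for $x\in\Omega_+$, of volume $2u$ and diameter $O(\delta)$. We map $x$ to a point of $C_x$ equivariantly.

The volumes of the intersections $C_xa\cap C_y$, divided by $2u$, define a doubly stochastic matrix on $\Gamma\backslash\Omega_+$ with finitely many non-zero entries in each row and column. By Hall's marriage theorem, there is an equivariant permutation $t$ of $\Omega_+$ such that $C_xa$ meets $C_{tx}$. Let $\Omega_-$ be a second copy of $\Omega_+$, whose points $x^*$ have images $x\iota$ and cells $C_x\iota$. Define $t$ on $\Omega_-$ by (3). Then (2) holds on $\Omega_-$ because $\iota a\iota=a^{-1}$. Finally, let $\chi_x$ be half of the indicator function of the cell of $x$.
\end{proof}

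By (1), a ball of radius $O(1)$ has $O(1/u)$ points of $\Omega$ over it.

\subsection{The weights on hexagons}

A pair $(x,y)\in\Omega^2$ is an {\it $r$-seam} if $\dist(x\sigma,y)\leq r$. This relation is symmetric. A triple $(x,y,z)\in\Omega^3$ is an {\it $r$-hexagon} if $(tx,y)$, $(ty,z)$ and $(tz,x)$ are $r$-seams. For small $r$, the projections of $x,tx,y,ty,z,tz$ are then the vertices of a convex hexagon $H(x,y,z)\subset\HH$ which is close to $xH_0$.

\begin{definition}
A weight is a $\Gamma$-invariant function $W:\Omega^3\to\R$ which is invariant under cyclic permutations and is supported on $O(\epsilon)$-hexagons. Its degree, its seam matrix and its imbalance are
$$
\deg_W(x)=\sum_{y,z}W(x,y,z),\qquad P_W(x,y)=\sum_zW(t^{-1}x,y,z),
$$
$$
E_W(x,y)=P_W(x,y)-P_W(y,x).
$$
The weight is balanced if $\deg_W=1$ and $E_W=0$.
\end{definition}

If $\deg_W=1$, then all rows and columns of $P_W$ sum to $1$, and those of $E_W$ sum to $0$.

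\begin{prop}
\label{prop:gluing}
Assume that there is a non-negative balanced weight $W$ such that $MW$ is integer-valued, where $M$ is a positive integer. Then the hypothesis of Proposition \ref{prop:action} holds with $N=O(M^2/u)$.
\end{prop}

\begin{proof}
Let $\Omega_1$ be the set of all $(x,y,z,i)$ with $1\leq i\leq MW(x,y,z)$. The first coordinate is an $M$-to-one map from $\Omega_1$ to $\Omega$. Put $(x,y,z,i)\cdot\tau=(y,z,x,i)$, and say that $(x,y,z,i)$ has type $(tz,x)$. There are $MP_W(x',x)$ elements of type $(x',x)$. The matrix $P_W$ is symmetric, and no element of the torsion-free group $\Gamma$ reverses a seam. Hence there is an equivariant involution $\sigma$ of $\Omega_1$ which sends type $(x',x)$ to type $(x,x')$.

This defines an action of $\Lambda_0$ on $\Omega_1$. The required estimate holds for $\sigma$ and $\tau$, and the action of $a=\tau\sigma$ covers $t$. We need to pass to a finite extension on which $\iota$ can be defined.

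Let $\Sigma$ be the product of the $\Lambda_0$-sets $\Gamma\backslash\Omega_1$ and $\Lambda_0/[\Lambda_0,\Lambda_0]\cong\Z/6$. Its map to $\Gamma\backslash\Omega$ is $m$-to-one, where $m=6M$. Take one hexagon for each $\tau$-orbit in $\Sigma$, and glue alternate sides according to $\sigma$. We obtain a bordered surface $Y$, possibly disconnected, whose boundary components correspond to the $a$-orbits in $\Sigma$. It covers the one-holed torus associated with $[\Lambda_0,\Lambda_0]$, so each compact component of $Y$ has positive genus.

Let $O$ be a finite $t$-orbit in $\Gamma\backslash\Omega$. Denote by $m_1,\ldots,m_r$ the degrees of the boundary circles of $Y$ over $O$, and by $m'_1,\ldots,m'_s$ the degrees of those over $O^*$. Both lists sum to $m$. To each circle over $O$ we assign the conjugacy class in the symmetric group $S_{2m}$ with cycle lengths
$$
m_1',m_1',\ldots,m_s',m_s'.
$$
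We do this for every finite orbit. All of these permutations are even.

We claim that $Y$ has a cover of degree $2m$ with these boundary monodromies. Every even permutation is a commutator in $S_{2m}$ by Ore \cite{Ore}. On a compact component, we can therefore satisfy the relation of the fundamental group by using one handle. A non-compact component is exhausted by connected finite unions of hexagons. Each such union has a boundary circle which is not a boundary circle of $Y$. The loops around its other boundary circles are then part of a free basis, so their monodromies can be prescribed. A cover is specified by one element of $S_{2m}$ for each glued side, and the claim follows by compactness.

The cover gives a $\Lambda_0$-set $\Sigma'$ with a $2m$-to-one map to $\Sigma$. Over both $O$ and $O^*$, it has two $a$-orbits of degree $m_im'_j$ for each pair $(i,j)$. Over an infinite $t$-orbit, it has $2m^2$ orbits of degree one. Since $O\neq O^*$ by Lemma \ref{lem:discrete}, there is an involution $\iota$ of $\Sigma'$ which covers $*$ and conjugates $a$ to $a^{-1}$. By (\ref{eq:presentation}), the group $\Lambda$ acts on $\Sigma'$.

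Let $\Omega^*$ be the fiber product of $\Sigma'$ and $\Omega$ over $\Gamma\backslash\Omega$. It is also the fiber product of $\Sigma'$ and $\Omega_1$ over $\Gamma\backslash\Omega_1$. The first description lifts $\iota$ to $\Omega^*$, and the second lifts $\sigma$ and $\tau$. The relations (\ref{eq:presentation}) still hold, and the map $\Omega^*\to\Omega$ is $2m^2$-to-one.
\end{proof}

\section{The construction of an almost balanced weight}

Put $\eta=\epsilon^A$, where $A\geq2$ is a large absolute constant which will be chosen at the end of \S\ref{sec:homology}. We write $r\lesssim s$ if $r\leq\epsilon^{-C}s$ for an absolute constant $C$ which {\it does not depend on $A$}. A family of numbers is {\it $\eta$-rational} if it has a common denominator which is at most $\eta^{-O(1)}$.

For a function $U$ on $\Omega^2$ or $\Omega^3$, let $\|U\|$ be the supremum over $x\in\Omega$ of the sum of $|U|$ over all tuples containing $x$.

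\subsection{The weight given by the Haar measure}
\label{sec:initial}

The shapes of hexagons are described by the manifold
$$
\mathcal{E}=\{(e_1,e_2,e_3)\in G^3:ae_1ae_2ae_3=1\}.
$$
It contains $(\sigma,\sigma,\sigma)$ and is invariant under cyclic permutations. Any two of the coordinates identify it with $G^2$.

\begin{lem}
\label{lem:measure}
There is a cyclically invariant probability measure $\nu$ on $\mathcal{E}$, supported within $O(\epsilon)$ of $(\sigma,\sigma,\sigma)$, with the following properties.
\begin{enumerate}
\item The density of $(e_1,e_2)$ is at least $1/12$ where both coordinates are within $2\epsilon$ of $\sigma$.
\item The density $q$ of $e_1$ has Lipschitz constant $\eta^{-O(1)}$, and
$$
\int_G|q(e)-q(e^{-1})|\,de\lesssim\eta .
$$
\end{enumerate}
\end{lem}

\begin{proof}
Choose $e_1$ and $e_2$ independently, with a density which is supported within $3\epsilon$ of $\sigma$, is at least $1$ within $2\epsilon$ of $\sigma$, and has Lipschitz constant $\lesssim1$. Let $\nu_0$ be the average of the resulting measure on $\mathcal{E}$ over the cyclic permutations. Its marginal density $q_0$ has Lipschitz constant $\lesssim1$. We compensate for the asymmetry of $q_0$ by hexagons in which two of the coordinates are almost half-turns.

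For $e$ near $\sigma$, there are half-turns $\iota_2(e)$ and $\iota_3(e)$, depending smoothly on $e$ and equal to $\sigma$ at $e=\sigma$, such that $(e,\iota_2(e),\iota_3(e))\in\mathcal{E}$. Indeed, the equation reads
$$
(a\iota_2a^{-1})(a^2\iota_3a^{-2})=(ae)^{-1}a^{-2}.
$$
At $e=\sigma$, it expresses a hyperbolic element as a product of two half-turns about distinct points. For a nearby hyperbolic element, we take the first center to be the projection of the old one to the new axis, and this determines the second center.

Now choose $e$ with density $q_0(e^{-1})$. Independently choose $h_1,\ldots,h_4$ with a density which is invariant under inversion, is supported within $\eta$ of the identity, and has Lipschitz constant $\eta^{-O(1)}$. Put
$$
e_2=h_1\iota_2(e)h_2,\qquad e_3=h_3\iota_3(e)h_4,\qquad e_1=(ae_2ae_3a)^{-1}.
$$
The density of $(e_2,e_3)$ has Lipschitz constant $\eta^{-O(1)}$, and so do all three marginal densities. The distributions of $e_2$ and $e_3$ are invariant under inversion. For fixed $h_1,\ldots,h_4$, the map $e\mapsto e_1$ is within $O(\eta)$ of the identity in the $C^1$ sense. Hence the density of $e_1$ differs from $q_0(e^{-1})$ by $\lesssim\eta$ in $L^1$. Let $\nu_1$ be the cyclic average of this distribution. Then $\nu=(\nu_0+3\nu_1)/4$ has both properties.
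\end{proof}

We now fix $\delta=\eta^{C}$, with $C\geq1$ an absolute constant so large that $\delta$ times the Lipschitz constant of $q$ is at most $\eta$. This determines $u$ and $\Omega$. Define
$$
W_0(x,y,z)=\frac1u\int_{\mathcal{E}}\int_G\chi_x(p)\,\chi_y(pae_1)\,\chi_z(pae_1ae_2)\,dp\,d\nu .
$$
By the invariance of the Haar measure and of $\nu$, this is a weight with $\deg_{W_0}=1$. It is at least $u^2/12$ on every $\epsilon$-hexagon. Its seam matrix is
$$
P_{W_0}(x,y)=\frac1u\iint\chi_{t^{-1}x}(pa^{-1})\,\chi_y(p')\,q(p^{-1}p')\,dp\,dp'=u\,q(x^{-1}y)+O(u\eta).
$$
Summing over the $O(1/u)$ relevant points $y$ and using Lemma \ref{lem:measure}, we get $\|E_{W_0}\|\lesssim\eta$.

Let $W_1$ be obtained by rounding the values of $W_0$ down to multiples of $1/\lceil\eta^{-1}u^{-2}\rceil$. Then $W_1$ is a non-negative $\eta$-rational weight, and
\begin{equation}
\label{eq:W1}
\|W_1-W_0\|\lesssim\eta,\qquad\|E_{W_1}\|\lesssim\eta,\qquad W_1\geq u^2/13\ \text{ on $\epsilon$-hexagons}.
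\end{equation}

We say that a weight $U$ is {\it negligible} if it is $\eta$-rational, is supported on $\epsilon$-hexagons, and satisfies $|U|\lesssim\eta u^2$ at every triple. By (\ref{eq:W1}), adding a negligible weight to $W_1$ keeps it non-negative when $A$ is large.

\subsection{The contraction of the imbalance}

The imbalance of $W_1$ may be supported on seams which belong to no $\epsilon$-hexagon, and there a negligible weight cannot reach it. We move it to better seams by adding a non-negative weight.

Let $\rho=c\epsilon$ with $c>0$ a small absolute constant. The constants in the expressions $O(\rho)$ below do not depend on $c$. We choose $c$ so that all the $O(\rho)$-hexagons which appear are $\epsilon$-hexagons.

We first fix a polygon in the tessellation. Take three boundary geodesics $g_i\langle a\rangle$ of the region $\Lambda_0H_0$ which are separated from $H_0$ by the side $[o,\sigma o]$, and number them counterclockwise starting from that side. Let $\xi_i$ be a non-zero nilpotent element of the Lie algebra of $G$ whose flow fixes the attracting point of $g_iag_i^{-1}$. These points are distinct, so $\xi_1,\xi_2,\xi_3$ is a basis. For every seam $(x,y)$ in the support of $E_{W_1}$, we can therefore write
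\begin{equation}
\label{eq:nilpotent}
x=y\sigma\exp(r_1\xi_1)\exp(r_2\xi_2)\exp(r_3\xi_3),\qquad r_i=O(\epsilon).
\end{equation}
The vectors $\mathrm{Ad}(g_ia^K)^{-1}\xi_i$ tend to zero as $K\to\infty$. Hence, for a large absolute constant $K$,
\begin{equation}
\label{eq:contract}
\dist\big(g_ia^K,\exp(r_i\xi_i)g_ia^K\big)\leq\rho/2 .
\end{equation}

For large $K$, the three sides $g_ia^K[o,\sigma o]$ are close to distinct points at infinity. Thus there is a finite connected union $\Pi$ of hexagons of $\Lambda_0H_0$, containing $\sigma H_0$, which has these three sides and $[o,\sigma o]$ on its boundary. Following the boundary of $\Pi$ counterclockwise from $\sigma o$ to $o$, we run along distinct geodesics $s_0\langle a\rangle,\ldots,s_l\langle a\rangle$, where $s_0=\sigma$ and $s_l=1$. Consecutive geodesics are joined by a side of a hexagon, which we call an {\it exit}. The three sides above are the {\it special} exits.

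Let $\rho_0=c'\rho$, where $c'>0$ is a small absolute constant depending on $\Pi$. Fix a $\Gamma$-invariant maximal $\rho_0$-separated set in $G$, called the {\it net}, and choose a nearest net point $b(g)$ for each $g\in G$. For each net point $b$, let $\mu_b$ be the uniform probability measure on a set of exactly $\lceil\epsilon^4/u\rceil$ points of $\Omega$ within $\rho_0$ of $b$. There are enough points by Lemma \ref{lem:discrete}. We make these choices equivariantly, and we write $\mu_g=\mu_{b(g)}$. The measures $\mu_g$ are $\eta$-rational, and their values are $\lesssim u$.

\begin{lem}
\label{lem:push}
There is a non-negative $\eta$-rational weight $U$ with $\|U\|\lesssim\eta$ such that $E_{W_1+U}$ is supported on $\rho$-seams and satisfies $|E_{W_1+U}|\lesssim\eta u$ at every pair.
\end{lem}

\begin{proof}
Consider a seam $(x,y)$ with $E_{W_1}(y,x)>0$. Put $h_0=y\sigma$. If the exit between $s_{j-1}\langle a\rangle$ and $s_j\langle a\rangle$ is the $i$-th special exit, put $h_j=h_{j-1}\exp(r_i\xi_i)$; otherwise put $h_j=h_{j-1}$. Then $h_l=x$ by (\ref{eq:nilpotent}).

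Let $x_0=y$ and $x_l=x$. For $0<j<l$, choose $x_j\in\Omega$ independently at random with distribution $\mu_{h_js_j}$. Assign the point $t^nx_j$ to the vertex $s_ja^no$ of $\Pi$. If $c'$ is small, this point is within $\rho/4$ of $h_js_ja^n$. Each hexagon of $\Pi$ thereby becomes an $O(\epsilon)$-hexagon in $\Omega$. The seams of these hexagons are $(x,y)$, the interior seams, each of which occurs once in each direction, and the exits. By (\ref{eq:contract}), all exits are $\rho$-seams.

Give each of these hexagons, together with its cyclic permutations, the coefficient $E_{W_1}(y,x)$. Take the expectation, and sum over all $(x,y)$ to define $U$. The seams $(x,y)$ cancel the imbalance of $W_1$, so only the exits contribute to $E_{W_1+U}$.

The sum of the coefficients over the seams with a given endpoint is $\lesssim\eta$, and the sum over the seams in a bounded ball is $\lesssim\eta/u$. Each random point takes a given value with probability $\lesssim u$. This gives $\|U\|\lesssim\eta$. At least one end of each exit is random and its two ends are independent, which gives the bound $\lesssim\eta u$ for each entry.
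\end{proof}

\subsection{The normalization of the degree}

We identify a point of $\Omega$ with its unit mass. For finitely supported signed measures $\alpha,\beta,\gamma$ on $\Omega$, put
$$
[\alpha,\beta,\gamma]=\alpha\otimes\beta\otimes\gamma+\beta\otimes\gamma\otimes\alpha+\gamma\otimes\alpha\otimes\beta .
$$
Its degree and its seam matrix are
\begin{equation}
\label{eq:bracket}
\begin{split}
\deg&=\beta(\Omega)\gamma(\Omega)\,\alpha+\gamma(\Omega)\alpha(\Omega)\,\beta+\alpha(\Omega)\beta(\Omega)\,\gamma,\\
P&=\gamma(\Omega)\,t\alpha\otimes\beta+\alpha(\Omega)\,t\beta\otimes\gamma+\beta(\Omega)\,t\gamma\otimes\alpha .
\end{split}
\end{equation}
If $\alpha,\beta,\gamma$ are supported within $O(\rho)$ of $g,g\tau,g\tau^2$, then $[\alpha,\beta,\gamma]$ is supported on $O(\rho)$-hexagons.

\begin{prop}
\label{prop:almost}
There is a negligible weight $U'$ such that $W_2=W_1+U+U'$ has degree $1$. Moreover, $\|W_2-W_0\|\lesssim\eta$, and the imbalance of $W_2$ is supported on $O(\rho)$-seams and is $\lesssim\eta u$ in absolute value.
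\end{prop}

\begin{proof}
The function $r=1-\deg_{W_1+U}$ is $\eta$-rational and $|r|\lesssim\eta$. Add the negligible weight $\sum_xr(x)[x,\mu_{x\tau},\mu_{x\tau^2}]$. The remaining error in the degree is a combination of the measures $\mu_b$ with coefficients $\lesssim\eta/u$ in absolute value.

Join each net point $b$ to $b\tau$ and to $b\tau^2$, equivariantly, by sequences of $O(1/\rho)$ points with steps of length at most $\rho$. For consecutive points $g$ and $g'$, the degree of $[\mu_{g'}-\mu_g,\mu_{g\tau},\mu_{g\tau^2}]$ is $\mu_{g'}-\mu_g$. Subtracting all of these brackets from $[\mu_b,\mu_{b\tau},\mu_{b\tau^2}]$, we get a combination of degree $3\mu_b$. We remove the remaining error with multiples of these combinations. Their sum is $\lesssim(\eta/u)u^3$ in absolute value, so it is negligible. All the added brackets are supported on $O(\rho)$-hexagons, and the last assertions follow from (\ref{eq:W1}) and Lemma \ref{lem:push}.
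\end{proof}

\section{The homology class of the imbalance}
\label{sec:homology}

From now on, $P$ and $E$ denote the seam matrix and the imbalance of $W_2$. Since the rows and columns of $E$ sum to zero,
$$
c_E=\sum_{x,y}E(x,y)\,[x\sigma,y]
$$
is a $\Gamma$-invariant $1$-cycle in $G$. Here $[x\sigma,y]$ is the geodesic segment, which has length $O(\rho)$.

We call a $\Gamma$-invariant, locally finite singular chain {\it small} if it is $\eta$-rational, its simplices have diameter $O(1)$ and Lipschitz constant $\lesssim1$, and the absolute values of the coefficients of the simplices meeting any unit ball have sum $\lesssim\eta/u$. The cycle $c_E$ is small by Proposition \ref{prop:almost}. We prove that it bounds a small chain, and then use this chain to remove the imbalance.

\subsection{The Gauss--Bonnet estimate}

Write $\bar x=\pr(x)$. Let $\omega$ be the connection form on $G$. It measures angles along the fibers of $\pr$ and vanishes along parallel transport, and $d\omega$ is the pullback of the area form.

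For $y$ close to $x\sigma$, let $\theta(x,y)$ be the angle from the vector $x$ to the segment $[\bar x,\bar y]$. It is close to $\pi/2$. Define a path $\gamma_{xy}$ from $x$ to $y$ in $G$ by rotating by $\theta(x,y)$, transporting along $[\bar x,\bar y]$, and rotating by $\pi-\theta(y,x)$. This path is homotopic, in a bounded set, to $\gamma_{x,x\sigma}$ followed by $[x\sigma,y]$. The rows of $E$ sum to zero, so the small cycle
$$
c'=\sum_{x,y}E(x,y)\,\gamma_{xy}
$$
differs from $c_E$ by the boundary of a small chain.

Consider the multiplicity function of the hexagons,
$$
F=\frac13\sum_{x,y,z}W_2(x,y,z)\,\mathbf{1}_{H(x,y,z)} .
$$
It is $\Gamma$-invariant and $\eta$-rational. Regarded as a $2$-current, it has boundary
$$
\partial F=\sum_x[\bar x,\overline{tx}]+\sum_{x,y}P(x,y)[\bar x,\bar y].
$$
The first sum vanishes because $x$ and $(tx)^*$ give the same segment with opposite orientations. Therefore
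\begin{equation}
\label{eq:projection}
\pr_*c'=2\,\partial F .
\end{equation}

Let $\phi$ be a compactly supported Lipschitz function on $X$, which we also lift to $\HH$ and to $G$. In all expressions involving $\phi$, sums and integrals are taken modulo $\Gamma$. For a large absolute constant $R$, put
$$
V(\phi)=\int_X\ \sup_{B(p,R)}|\nabla\phi|\ dp .
$$

\begin{lem}
\label{lem:GB}
With $D$ as in (\ref{eq:u}), we have
$$
\Big|\int_{c'}\phi\,\omega-2\int_X(F-D)\phi\Big|\lesssim\frac{\eta}{u}V(\phi).
$$
\end{lem}

\begin{proof}
For $H=H(x,y,z)$ with exterior angles $\kappa_v$ at its six vertices $v$, define
$$
\ell_H(\phi)=\sum_v\Big(\kappa_v-\frac\pi2\Big)\phi(v)-\int_H\phi+\frac\pi3\big(\phi(\bar x)+\phi(\bar y)+\phi(\bar z)\big).
$$
By the Gauss--Bonnet formula, $\ell_H$ vanishes on constants. We evaluate the sum $L=\frac13\sum W_2(x,y,z)\ell_{H(x,y,z)}(\phi)$ in two ways.

Let $\theta_-(x)$ and $\theta_+(x)$ be the angles from the vector $x$ to the incoming and outgoing directions at $\bar x$ of the broken geodesic through the points $\overline{t^nx}$. A hexagon with a seam $(x,y)$ has exterior angle $\theta(x,y)-\theta_-(x)$ at $\bar x$, and exterior angle $\pi-\theta(y,x)+\theta_+(y)$ at $\bar y$. The rows and columns of $P$ sum to $1$, so the angle terms in $L$ add up to
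\begin{multline*}
\sum_{x,y}P(x,y)\Big[\Big(\theta(x,y)-\frac\pi2\Big)\phi(\bar x)-\Big(\theta(y,x)-\frac\pi2\Big)\phi(\bar y)\Big]\\
+\sum_x\big(\theta_+(x)-\theta_-(x)\big)\phi(\bar x).
\end{multline*}
The first sum equals $\frac12\int_{c'}\phi\,\omega$. The second vanishes, since $x$ and $x^*$ have the same base point and opposite turning angles. By Lemma \ref{lem:discrete} and (\ref{eq:u}),
$$
\frac\pi3\sum_x\phi(\bar x)=D\sum_xu\,\phi(\bar x)=D\int_X\phi+O(\delta/u)V(\phi).
$$
Thus
$$
L=\frac12\int_{c'}\phi\,\omega-\int_X(F-D)\phi+O(\delta/u)V(\phi).
$$

It remains to show that $|L|\lesssim(\eta/u)V(\phi)$. Since $\ell_H$ vanishes on constants, $|\ell_H(\phi)|$ is at most a constant times the supremum of $|\nabla\phi|$ near $H$. Hence replacing $W_2$ by $W_0$ changes $L$ by $\lesssim(\eta/u)V(\phi)$. For the same reason, moving the vertices of $H$ by $O(\delta)$ changes $\ell_H(\phi)$ by $O(\delta)$ times this supremum.

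For $e\in\mathcal{E}$, let $H_e$ be the hexagon with vertices $o$, $ao$, $ae_1o$, $ae_1ao$, $ae_1ae_2o$, $ae_1ae_2ao$. By the definition of $W_0$, up to a further error $O(\delta/u)V(\phi)$, the sum $L$ is
$$
\frac1{3u}\int_{\mathcal{E}}\int_{\Gamma\backslash G}\ell_{pH_e}(\phi)\,dp\,d\nu .
$$
For every $z\in\HH$ we have $\int_{\Gamma\backslash G}\phi(pz)\,dp=\int_X\phi$. Since $\ell_{H_e}$ is a signed measure of total mass zero, the inner integral vanishes.
\end{proof}

\subsection{The imbalance bounds a small chain}

We will use the following form of the max-flow min-cut theorem \cite{Gale}. Let integers $s_p$ be assigned to the vertices of a locally finite graph, and let $C$ be an integer. Assume that $|\sum_{p\in Q}s_p|\leq C|\partial Q|$ for every finite set $Q$ of vertices, where $\partial Q$ is the set of edges leaving $Q$. Then $\sum s_p\,p$ is the boundary of an integral $1$-chain with coefficients at most $C$ in absolute value. The case of an infinite graph follows from the finite case by collapsing the complement of a finite set to one vertex and using compactness (compare \cite{BW}).

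\begin{prop}
\label{prop:bounds}
The cycle $c_E$ is the boundary of a small $2$-chain.
\end{prop}

\begin{proof}
It is enough to prove this for $c'$. Take a $\Gamma$-invariant maximal $\epsilon$-separated set in $\HH$, and subdivide its Delaunay cells to get a $\Gamma$-invariant geodesic triangulation $\mathcal{T}$. The triangles have sides at least $\epsilon$ and circumradii at most $\epsilon$. Hence they are uniformly bi-Lipschitz to an equilateral triangle of side $\epsilon$, and the valences are bounded.

Equivariantly choose a point of $G$ over each vertex $p$, and let $O_p$ be the loop around the fiber through it. Lift each edge to a path of length $O(1)$ between the chosen points. The lifted boundary of a triangle $T$ is homotopic in $\pr^{-1}(T)$ to $O(1)$ turns around a fiber. So there is an integral $2$-chain $\widehat T$ of bounded complexity which projects to $T$, and whose boundary is the lifted boundary of $T$ plus a bounded multiple of a loop $O_p$.

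Join the endpoints of the paths in $c'$ to nearby chosen points. Each resulting path is homotopic, in a set of diameter $O(1)$, to a concatenation of $\lesssim1$ lifted edges and loops $O_p$. The homotopy can be taken with Lipschitz constant $\lesssim1$, since the universal cover of the preimage of a disk under $\pr$ is the product of the disk and a line. The joining paths cancel because $c'$ is a cycle. We obtain
$$
c'=\partial B+\widehat c_0+\sum_ps'_pO_p ,
$$
where all three terms are given by small chains, and $\widehat c_0$ is the lift of a simplicial cycle $c_0$ of $\mathcal{T}$.

The current $\pr_*B$ is given by an $\eta$-rational function $F_B$, whose $L^1$-norm on any unit ball is $\lesssim\eta/u$. By (\ref{eq:projection}), the function
$$
f=2(F-D)-F_B
$$
has boundary $c_0$. Thus $f$ is constant on each triangle, and its jumps across the edges are $\lesssim\eta/u$. It is $\eta$-rational because $D$ is an integer.

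For a finite set $Q$ of vertices of $\mathcal{T}/\Gamma$, let $\phi_Q$ be the barycentric interpolation of the indicator function of $Q$. Then $V(\phi_Q)\lesssim|\partial Q|$. When $Q$ is a single vertex, Lemma \ref{lem:GB} and the smallness of $c'$ and $B$ give $|\int f\phi_Q|\lesssim\eta/u$. Since $\int\phi_Q$ is comparable to $\epsilon^2$, the bound on the jumps implies that $|f|\lesssim\eta/u$ everywhere. Therefore the chain $B'=B+\sum_Tf(T)\widehat T$ is small. It projects to $2(F-D)$, and
$$
c'=\partial B'+\sum_ps_pO_p
$$
with $\eta$-rational coefficients $s_p$.

Integrating $\phi\,\omega$ over this identity and applying Stokes' theorem, we get
$$
\int_{c'}\phi\,\omega=\int_{B'}d\phi\wedge\omega+2\int_X(F-D)\phi+2\pi\sum_ps_p\phi(p).
$$
The first term on the right is $\lesssim(\eta/u)V(\phi)$ in absolute value. Lemma \ref{lem:GB} with $\phi=\phi_Q$ now gives
$$
\Big|\sum_{p\in Q}s_p\Big|\lesssim\frac\eta u\,|\partial Q|
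$$
for every finite $Q$. Clearing denominators and applying the max-flow min-cut theorem on $\mathcal{T}/\Gamma$, we write $\sum s_p\,p$ as the boundary of an $\eta$-rational $1$-chain with coefficients $\lesssim\eta/u$. Replacing each edge by the cylinder over it gives a small chain with boundary $\sum s_pO_p$.
\end{proof}

\subsection{The removal of the imbalance}

\begin{thm}
\label{thm:balanced}
If $A$ is a sufficiently large absolute constant, then there is a non-negative, $\eta$-rational, balanced weight.
\end{thm}

\begin{proof}
Call a matrix $\alpha\otimes\beta$ {\it elementary} if $\alpha$ and $\beta$ have total mass zero and are supported within $O(\rho)$ of $g\sigma$ and $g$, respectively, for some $g\in G$. In this case $[t^{-1}\alpha,\beta,\mu_{g\tau}]$ is supported on $O(\rho)$-hexagons. By (\ref{eq:bracket}), its degree is zero and its seam matrix is exactly $\alpha\otimes\beta$. We claim that $E$ is a $\Gamma$-invariant, $\eta$-rational combination of elementary matrices,
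\begin{equation}
\label{eq:elementary}
E=\sum_ir_i\,\alpha_i\otimes\beta_i,\qquad\text{with}\quad\sum_i|r_i|\,|\alpha_i|\otimes|\beta_i|\lesssim\eta u\ \text{ at every pair}.
\end{equation}

Write $\mu'_b=\mu_{b\sigma}$, and for net points $b,b'$ at distance $O(\rho)$ put
$$
\langle b,b'\rangle=\mu'_b\otimes(\mu_{b'}-\mu_b).
$$
For a seam $(x,y)$ in the support of $E$, with $b=b(x\sigma)$ and $b'=b(y)$, we have the identity
\begin{align*}
x\otimes y={}&(x-\mu'_b)\otimes(y-\mu_b)+(\mu'_b-\mu'_{b'})\otimes(y-\mu_{b'})\\
&+x\otimes\mu_b+\mu'_{b'}\otimes(y-\mu_{b'})+\langle b,b'\rangle .
\end{align*}
Multiply it by $E(x,y)$ and sum. The first two terms are elementary, and their sums satisfy the bound in (\ref{eq:elementary}) because $|E|\lesssim\eta u$. The third term depends only on $x$ and the fourth only on $y$, so their sums vanish. What remains is $\Psi(c_E)$, where the linear map $\Psi$ sends a short path from $g$ to $g'$ to $\langle b(g),b(g')\rangle$.

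The map $\Psi$ sends the boundary of a triangle of diameter $O(\rho)$ to an elementary matrix, since
$$
\langle b,b'\rangle+\langle b',b''\rangle-\langle b,b''\rangle=(\mu'_{b'}-\mu'_b)\otimes(\mu_{b''}-\mu_{b'}).
$$
Subdivide the chain of Proposition \ref{prop:bounds} barycentrically $O(\log(1/\epsilon))$ times, and fill the difference between each segment of $c_E$ and its subdivision by degenerate triangles. This expresses $c_E$ as the boundary of a small chain whose triangles have diameter $O(\rho)$. Hence $\Psi(c_E)$ is a combination of elementary matrices whose absolute values have sum $\lesssim(\eta/u)u^2$ at every pair. This proves (\ref{eq:elementary}).

Let $g_i$ be the points associated with the terms of (\ref{eq:elementary}), chosen equivariantly. The weight
$$
U''=-\frac12\sum_ir_i\,[t^{-1}\alpha_i,\beta_i,\mu_{g_i\tau}]
$$
is negligible. It has degree zero and seam matrix $-E/2$, so its imbalance is $-E$. Therefore
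$$
W=W_1+U+U'+U''
$$
is balanced and $\eta$-rational. The weights $W_1$ and $U$ are non-negative. The weight $U'+U''$ is supported on $\epsilon$-hexagons and is bounded by $\epsilon^{A-C}u^2$, where $C$ does not depend on $A$. Taking $A=C+2$, we conclude from (\ref{eq:W1}) that $W\geq0$.
\end{proof}

\section{The finite covers and their Teichm\"uller spaces}
\label{sec:covers}

We now prove the theorems stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume first that $\epsilon$ is small. Since $A$ is an absolute constant, both $1/u$ and the common denominator $M$ of the weight in Theorem \ref{thm:balanced} are at most $\epsilon^{-O(1)}$. Propositions \ref{prop:gluing} and \ref{prop:action} give a cover of $X$ of degree $O(M^2/u)\leq\epsilon^{-O(1)}$ which is $(1+O(\epsilon))$-bi-Lipschitz to $\HH/\Lambda'$, with $\Lambda'<\Lambda$ torsion-free.

For an arbitrary $\epsilon\leq1/2$, apply this with $\epsilon^j$ in place of $\epsilon$, where $j$ is a large absolute constant. The bi-Lipschitz constant is then at most $1+\epsilon$.
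\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Apply the previous proof to $X$ and to $S$, with $\epsilon/3$ in place of $\epsilon$. We get covers $X'$ and $S'$ of degree at most $\epsilon^{-O(1)}$ which are $(1+\epsilon/3)$-bi-Lipschitz to $\HH/\Lambda'$ and $\HH/\Lambda''$, where $\Lambda'$ and $\Lambda''$ are subgroups of $\Lambda$. Comparing areas, the index of $\Lambda''$ in $\Lambda$ is $12(g-1)$ times the degree of $S'\to S$. The index of $\Lambda'\cap\Lambda''$ in $\Lambda'$ is no larger.

The subgroup $\Lambda'\cap\Lambda''$ defines a cover of $X'$ and a cover of $S'$, and these are $(1+\epsilon/3)^2$-bi-Lipschitz to each other. The first has degree at most $\epsilon^{-O(1)}(g-1)$ over $X$. The bound on the genus follows from the multiplicativity of the Euler characteristic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
A $(1+\epsilon)$-bi-Lipschitz map which preserves orientation is $(1+\epsilon)^2$-quasiconformal. So (1) implies (3) by Theorem \ref{thm:two}, and (3) clearly implies (2).

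Condition (1) says that the translation lengths of the non-trivial elements of the covering group have a positive lower bound. This holds for a cover of a compact surface. It is preserved by a $K$-quasiconformal map, which changes translation lengths by a factor of at most $K$ (see \cite{Wolpert}). It also passes from a subgroup of finite index to a torsion-free group containing it. Thus (2) implies (1).

Finally, assume (1), and fix a cocompact Fuchsian group. It has a torsion-free subgroup of finite index, which uniformizes a compact surface $S$. Let $[f:X'\to Y]$ be a point of $T(X')$, where $X'$ is a finite cover of $X$. Then $Y$ satisfies (1), so it has a finite cover $Y'$ which is $K$-quasiconformal to a cover of $S$, with $K$ as close to $1$ as we wish. Let $X''$ be the cover of $X'$ which corresponds to $Y'$ under $f$. The image of $[f]$ in $T(X'')$ is within $\frac12\log K$ of a point uniformized by a subgroup of the given group.
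\end{proof}

\end{document}
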